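\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{color}
\usepackage{paralist}
\usepackage[colorlinks,citecolor=magenta,urlcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand\Defn[1]{\textbf{\color{blue}#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Fan}{Fan}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\dist}{dist}

\title[Realization spaces under derived subdivisions]{Derived subdivisions turn realization spaces into diffeomorphism groups}
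\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Realization space; derived subdivision; Steinitz's theorem; Smale conjecture}
\subjclass[2020]{52B11, 52B70, 57Q15, 57R50}

\begin{document}

\begin{abstract}
We show that for $d\le 4$, the realization spaces of the iterated derived subdivisions of a PL $d$-sphere converge to $\Diff(S^d)/\Or(d+1)$. As a consequence, Steinitz's theorem on the contractibility of realization spaces holds in the limit for simplicial $4$-polytopes, and fails in the limit in every higher dimension.
\end{abstract}

\maketitle

\subsection{Steinitz's theorem in the limit}
Let $\Delta$ be a PL $d$-sphere with vertex set $V$, where $d\ge1$, and put $n=d+1$. A \Defn{convex realization} of $\Delta$ is a map $V\to\R^n$ that identifies $\Delta$ with the boundary complex of a polytope having the origin in its interior. We write $\cP(\Delta)$ for the space of these maps, and call
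\[\cR(\Delta):=\cP(\Delta)/\GL_n(\R)\]
the \Defn{realization space} of $\Delta$. Forgetting the position of the origin gives a homotopy equivalence with the usual space of realizations modulo affine maps.

To form a \Defn{derived subdivision} $\sd\Delta$, one picks a point in the relative interior of each face and stars the faces at these points, the largest faces first. Pulling the new points slightly outwards turns a convex realization of $\Delta$ into one of $\sd\Delta$. This gives a map $\cR(\Delta)\to\cR(\sd\Delta)$, well defined up to homotopy (details follow in Section~\ref{sec:reg}). The \Defn{stable realization space} $\cR_\infty(\Delta)$ is the mapping telescope of
\[\cR(\Delta)\longrightarrow\cR(\sd\Delta)\longrightarrow\cR(\sd^2\Delta)\longrightarrow\cdots,\]
so that its homotopy groups are the direct limits of those of the spaces $\cR(\sd^k\Delta)$. Adiprasito and Izmestiev \cite{AI} proved that $\cR_\infty(\Delta)$ is never empty. Our main result identifies this space.

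\begin{thm}\label{thm:main}
If $\Delta$ is a PL $d$-sphere and $d\le4$, then $\cR_\infty(\Delta)$ is weakly homotopy equivalent to $\Diff(S^d)/\Or(d+1)$.
\end{thm}

\begin{thm}\label{thm:high}
For every $d$, the weak homotopy type of $\cR_\infty(\Delta)$ depends only on $d$. If $d\ge4$, then $\Diff(S^4)/\Or(5)$ is a retract of it, up to weak homotopy equivalence.
\end{thm}

Steinitz's theorem has two halves: every $2$-sphere is polytopal, and its realization space is contractible, cf.\ \cite[Part IV]{RG}. Both fail for simplicial $3$-spheres. In particular, there are simplicial $4$-polytopes with disconnected realization space \cite{BG}, and in unbounded dimension the realization space of a simplicial polytope can have the homotopy type of any finite complex \cite{Mnev,AP}. The theorem of \cite{AI} says that derived subdivisions repair the first half. We can now say when they repair the second.

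\begin{cor}\label{cor:steinitz}
Let $\Delta$ be a PL $d$-sphere.
\begin{compactenum}[\rm (a)]
\item If $d\le3$, then every map from a sphere to $\cR(\Delta)$ becomes null-homotopic in some $\cR(\sd^k\Delta)$. In particular, any two realizations of a simplicial $4$-polytope become isotopic, up to a linear map, after finitely many derived subdivisions.
\item If $d=4$, then $\cR_\infty(\Delta)$ is connected if and only if every orientation-preserving diffeomorphism of $S^4$ is smoothly isotopic to the identity.
\item If $d\ge4$, then some $\cR(\sd^m\Delta)$ contains a loop that has infinite order in $\pi_1\cR(\sd^k\Delta)$ for all $k\ge m$.
\end{compactenum}
\end{cor}

\begin{proof}
The inclusion $\Or(d+1)\subset\Diff(S^d)$ is a homotopy equivalence for $d\le3$. This is elementary for $d\le 1$, and is due to Smale \cite{Smale} for $d=2$ and to Hatcher \cite{Hatcher} for $d=3$. So (a) follows from Theorem~\ref{thm:main}, and so does (b). The space $\Diff(S^4)/\Or(5)$ is homotopy equivalent to the group $\Diff(D^4,\partial)$ of diffeomorphisms of the disc that fix the boundary, and Watanabe \cite{Watanabe} proved that $\pi_1\Diff(D^4,\partial)\otimes\mathbb{Q}\ne0$. Now (c) follows from Theorem~\ref{thm:high}.
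\end{proof}

The proof of Theorem~\ref{thm:main} for a given $d$ uses the homotopy type of $\Diff(S^m)$ only for $m<d$. Hence the case $d=3$ of (a) is in fact \emph{equivalent} to Hatcher's theorem.

That spaces of simplexwise linear maps are related to smooth structures is an old idea, going back to Cairns \cite{Cairns}, Whitehead \cite{Whitehead} and Kuiper \cite{Kuiper}. The closest earlier results concern such maps without any convexity. Bloch, Connelly and Henderson \cite{BCH} proved that the simplexwise linear homeomorphisms of a convex $2$-disc form a contractible space, and deduced Smale's theorem. Bing and Starbird \cite{BS} showed that PL isotopies in $\R^3$ can be made linear after subdivision. Our proof has three steps: we pass from polytopes to fans, from fans to Lipschitz homeomorphisms, and from these to diffeomorphisms. The first two steps work in every dimension.

\subsection{Making a family of fans regular}\label{sec:reg}
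Let $C$ be the cone over $\Delta$. It consists of the nonnegative combinations $\sum_v\xi_v v$ whose support is a face, and we identify each face with the cone over it. A map $V\to\R^n$ extends to a map $F\colon C\to\R^n$ that is linear on faces. If $F$ is a homeomorphism, we call it a \Defn{fan realization}. These form an open set $\Fan(\Delta)\subset(\R^n)^V$. A \Defn{wall} is a cone of codimension one. A fan is \Defn{regular} if some function that is linear on its cones is strictly convex across all its walls. We write $\Reg(\Delta)\subset\Fan(\Delta)$ for the set of regular realizations. We need the following fact from \cite[proof of Thm.~1, Claim~3]{AI}.

\begin{lem}\label{lem:AI}
Let $T$ be an iterated derived subdivision of a complete simplicial fan $\Sigma$. Suppose that some convex function is linear on the cones of $T$ and strictly convex across the walls of $\Sigma$. Then $T$ is regular. In particular, $T$ is regular if $\Sigma$ is.
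\end{lem}

Once we fix the coefficients of the new vertices, derived subdivision is a map $\Fan(\Delta)\to\Fan(\sd\Delta)$ that preserves regularity. The possible coefficients form a convex set, so different choices give homotopic maps.

A regular realization $(x_v)$ can be rescaled to a convex realization $(x_v/t_v)$. The admissible vectors $(t_v)$ are the values at the $x_v$ of the positive, strictly convex functions that are linear on the cones. They form a nonempty convex set, and admissibility is an open condition in $(x,t)$. By a partition of unity, $\cP(\Delta)\subset\Reg(\Delta)$ is therefore a weak homotopy equivalence.

All these maps commute with the action of $\GL_n(\R)$. Each space of realizations or of homeomorphisms of $\R^n$ in this paper is a principal bundle over its quotient by this group: to get a local section, normalize the images of $n$ suitable points. So equivariant weak equivalences descend to the quotients. In particular, $\cR(\Delta)$ is weakly equivalent to $\Reg(\Delta)/\GL_n(\R)$. This is how the map $\cR(\Delta)\to\cR(\sd\Delta)$ is to be understood, and we may compute $\cR_\infty(\Delta)$ from the spaces $\Reg(\sd^k\Delta)$.

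Let $S$ be a compact metric space. A \Defn{family} $(T_s)_{s\in S}$ of $m$-fold derived subdivisions of $C$ is one in which the coefficients of all new vertices depend continuously on $s$.

\begin{thm}\label{thm:reg}
For every continuous family $F_s\in\Fan(\Delta)$, $s\in S$, there are an integer $m$ and a family $T_s$ of $m$-fold derived subdivisions of $C$ such that all the fans $F_s(T_s)$ are regular.
\end{thm}

For a single fan, one cuts along suitable hyperplanes \cite{AI}. This cannot be done continuously, since a moving vertex may cross a hyperplane. We will cut along many level sets instead, and use at each $s$ only those that keep away from the vertices.

Call a family of functions $g=(g_s)$ on $C$ \Defn{adapted} if $g_s$ is linear on the cones of $T_s$ and its values at the vertices are continuous in $s$. This property survives further derived subdivisions.

\begin{lem}\label{lem:max}
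Let $g$ and $\nu\ge0$ be adapted, and let $\eta>0$. Assume that the set of vertices at which $\nu_s$ vanishes does not depend on $s$, and that $g_s$ vanishes at these vertices. Then, after further derived subdivisions, there are numbers $c_j\in(0,\eta]$ and continuous weights $w_j\colon S\to[0,1]$ with $\sum_j w_j=1$ such that
\[\sum\nolimits_j w_j(s)\max(g_s,c_j\nu_s)\]
is adapted.
\end{lem}

\begin{proof}
The \emph{ratio} of a point $p$ with $\nu_s(p)>0$ is $r(p)=g_s(p)/\nu_s(p)$. Let $N$ be the number of vertices of $T_s$ that have a ratio, and let $R_s$ be the set of their ratios. Put $\delta=\eta/(4N+4)$, and $c_j=4\delta j$ for $j=1,\dots,N+1$. Each element of $R_s$ is at distance less than $2\delta$ from at most one $c_j$. So the numbers $\max(0,\dist(c_j,R_s)-\delta)$ are not all zero, and we normalize them to obtain the weights $w_j(s)$.

We perform $N+1$ derived subdivisions. Put $\delta'=\delta/(2N+2)$. In round $j$, consider a cone on which $\nu$ is not identically zero, and let $a$ and $b$ be the smallest and the largest ratio of its vertices. We choose its new point $p$ so that
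\begin{compactenum}[\rm (i)]
\item $r(p)$ differs by less than $\delta'$ from the point of $[a,b]$ nearest to $c_j$, and
\item $r(p)=c_j$ whenever $a+\delta/2\le c_j\le b-\delta/2$.
\end{compactenum}
For each $s$ these conditions define a convex set. They can be met continuously near any $s_0$: solve $r(p)=c_j$ if $a<c_j<b$ at $s_0$, and use constant coefficients otherwise. A partition of unity gives a continuous choice on all of $S$. In the remaining cones we take barycenters.

By (i), every vertex present before round $j$ has a ratio within $(j-1)\delta'$ of $R_s\cup\{c_1,\dots,c_{j-1}\}$, if it has one at all. Suppose that $w_j(s)>0$. Then all these ratios differ from $c_j$ by more than $\delta/2$. By (ii), every cone on which $g_s-c_j\nu_s$ takes both signs receives its new point on the zero set of this function. After round $j$ there is thus no cone on which it takes both signs, and $\max(g_s,c_j\nu_s)$ is linear on all cones.
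\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:reg}}]
We glue local convex functions by taking maxima, in the manner of Richberg \cite{Richberg}. For each $s$ we identify $C$ with $\R^n$ by means of $F_s$. Call a point $x$ \emph{ordinary} if it lies in the interior of a maximal cone of $\Delta$ or in the relative interior of a wall of $\Delta$. In the first case put $\beta_x=0$. In the second, let $\beta_x$ be the distance function from the hyperplane spanned by that wall. A function $f$ is \Defn{$\kappa$-convex at $x$} if $f-\kappa\beta_x$ is convex near $x$. This property is preserved by maxima and by convex combinations.

For a face $\sigma$ of $\Delta$, possibly empty, let
\[O_\sigma=\{x:\xi_v(x)>0\text{ for all }v\in\sigma\},\qquad \nu_\sigma=\sum\nolimits_{v\notin\sigma}\xi_v.\]

\noindent\textbf{Claim:} Let $\sigma$ have at most $n-1$ vertices. After further derived subdivisions, there is an adapted $\psi_\sigma$ that vanishes on $\sigma$ and, for every $s$, is $1$-convex at all ordinary points of $O_\sigma$.

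The case $\sigma=\emptyset$ proves the theorem. Indeed, a PL function that is locally convex outside a set of codimension two is convex, so Lemma~\ref{lem:AI} applies.

We prove the claim by descending induction on $\sigma$. If $\sigma$ is a wall, a large multiple of $\nu_\sigma$ will do. So let $\sigma$ have at most $n-2$ vertices, and suppose that $\psi_{\sigma\cup u}$ has been constructed for all vertices $u$ of the link of $\sigma$. Write $\nu=\nu_\sigma$. By compactness there is a constant $B$ such that $|\psi_{\sigma\cup u}|\le B\nu$ for all $u$ and $s$, and such that $\nu$ is $(-B)$-convex at every ordinary point.

Let $\pi_s$ be the orthogonal projection to the complement of $\lin\sigma$. It maps the cone over the link of $\sigma$ homeomorphically onto this complement. Let $Z$ be the section $\nu=1$ of that cone. By compactness there is a $\theta\in(0,\pi/2)$ with the following property: if $z,z'\in Z$ and the angle between $\pi_sz$ and $\pi_sz'$ is at most $\theta$ for some $s$, then $|\xi_u(z)-\xi_u(z')|<1/n$ for all $u$. Choose $z_1,\dots,z_N\in Z$ so dense that, for every $s$, every direction in the image of $\pi_s$ is within $\theta/2$ of some $\pi_sz_i$. Choose vertices $u_i$ with $\xi_{u_i}(z_i)\ge1/n$, and define linear functions
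\[\ell_i(x)=\langle\pi_sz_i,x\rangle/|\pi_sz_i|.\]

Let $x\in O_\sigma$. Then $\max_j\ell_j(x)\ge|\pi_sx|\cos(\theta/2)$, whereas $\ell_i(x)\le|\pi_sx|\cos\theta$ if $\xi_{u_i}(x)=0$. Moreover, $|\pi_sx|$ is at least a fixed positive multiple of $\nu(x)$. So for small $\eps>0$ and $\gamma>0$ the functions
\[f_i=\ell_i+\eps\,\psi_{\sigma\cup u_i}\]
satisfy the following alternative, for every $s$, every $i$ and every ordinary $x\in O_\sigma$:
\begin{equation}\label{eq:alt}
f_i\text{ is $\eps$-convex at $x$,}\qquad\text{or}\qquad f_i(x)\le\max\nolimits_jf_j(x)-\gamma\,\nu(x).
\end{equation}

Choose $\eta>0$ with $B\eta<\eps/2$ and $2N\eta<\gamma$. Put $g_1=f_1$. For $i=2,\dots,N$, apply Lemma~\ref{lem:max} to $g_{i-1}-f_i$ and $\nu$, and add $f_i$ to the result. We obtain an adapted family
\[g_i=\sum\nolimits_j w_{ij}(s)\max(g_{i-1},\,f_i+c_{ij}\nu),\qquad 0<c_{ij}\le\eta,\]
which vanishes on $\sigma$ and satisfies
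\[\max(g_{i-1},f_i)\le g_i\le\max(g_{i-1},f_i+\eta\nu).\]

Fix $s$ and an ordinary point $x\in O_\sigma$; note that $\nu(x)>0$. Call a function \emph{good} if it is $(\eps/2)$-convex at $x$, and put
\[a_i=\max\nolimits_jf_j(x)-(\gamma-2i\eta)\,\nu(x).\]
If $f_i(x)>a_0$, then $f_i+c\nu$ is good for all $c\in[0,\eta]$, by \eqref{eq:alt}. We show by induction that $g_i$ is good whenever $g_i(x)>a_i$. This is clear for $i=1$. For $i>1$, assume $g_i(x)>a_i$ and distinguish three cases.
\begin{compactitem}
\item If $f_i(x)\le a_0$, then $g_{i-1}(x)>a_i>f_i(x)+\eta\nu(x)$. So $g_{i-1}$ is good, and $g_i=g_{i-1}$ near $x$.
\item If $g_{i-1}(x)\le a_{i-1}$, then $f_i(x)>a_i-\eta\nu(x)>a_{i-1}$. So near $x$, the function $g_i$ is an average of the good functions $f_i+c_{ij}\nu$.
\item Otherwise $g_{i-1}$ and all the $f_i+c_{ij}\nu$ are good, and hence so is $g_i$.
\end{compactitem}
Since $g_N(x)\ge\max_jf_j(x)>a_N$, the function $g_N$ is good. We can therefore take $\psi_\sigma=2g_N/\eps$.
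\end{proof}

\begin{cor}\label{cor:fan}
The inclusions $\Reg(\sd^k\Delta)\subset\Fan(\sd^k\Delta)$ induce a weak homotopy equivalence of mapping telescopes.
\end{cor}

\begin{proof}
Consider a family in $\Fan(\sd^k\Delta)$ that is parametrized by a disc and regular over its boundary. By Theorem~\ref{thm:reg}, some family of $m$-fold derived subdivisions of it is regular everywhere. Interpolate linearly between the coefficients of these subdivisions and those used in the telescope. Over the boundary all intermediate fans are regular, by Lemma~\ref{lem:AI}. Hence all relative homotopy classes vanish in the limit.
\end{proof}

\subsection{Fans and Lipschitz homeomorphisms}
From now on, \emph{homogeneous} means positively homogeneous of degree one, and $\|\cdot\|$ denotes the Lipschitz norm. For a rational subspace $E\subset\R^n$, consider the functions on $E$ that are linear on the cones of some complete rational fan. Let $\cC(E)$ be their closure in the Lipschitz norm. Let $\cH_n$ be the space of bi-Lipschitz homeomorphisms of $\R^n$ whose components lie in $\cC(\R^n)$. Put
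\[\lambda(F)=\inf_{x\ne y}\frac{|F(x)-F(y)|}{|x-y|}.\]
A Lipschitz map $F\colon\R^n\to\R^n$ with $\lambda(F)>0$ is injective and proper, and so is a homeomorphism by invariance of domain. Since $|\lambda(F)-\lambda(F')|\le\|F-F'\|$, the set $\cH_n$ is open in the Banach space $\cC(\R^n)^n$.

\begin{thm}\label{thm:lip}
For every PL $d$-sphere $\Delta$, the space $\cR_\infty(\Delta)$ is weakly homotopy equivalent to $\cH_n/\GL_n(\R)$.
\end{thm}

\begin{proof}
By \cite{AI} we may assume that $\Fan(\Delta)$ is nonempty. As it is open, $\Delta$ is then realized by a rational fan $T_0$ in $\R^n$. Enumerate the rational hyperplanes through the origin as $H_1,H_2,\dots$. Let $T_k$ be a rational derived subdivision of $T_{k-1}$ in which every cone that crosses $H_k$ receives its new point on $H_k$. Then no cone of $T_k$ crosses $H_k$, so every complete rational fan is refined by some $T_k$; compare \cite[Ch.~1, Lem.~4]{Zeeman}.

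Let $L_k$ be the vector space of maps $\R^n\to\R^n$ that are linear on the cones of $T_k$. Then $\Fan(\sd^k\Delta)=L_k\cap\cH_n$. The inclusions $L_k\subset L_{k+1}$ are derived subdivision maps, and the union of the $L_k$ is dense in $\cC(\R^n)^n$. By a partition of unity, every compact family in the open set $\cH_n$ can be approximated uniformly by a family in some $L_k$. The linear homotopy between the two families stays in $\cH_n$, and stays in $L_k$ over those parameters where the original family lies in $L_k$. Thus the telescope of the spaces $\Fan(\sd^k\Delta)$ is weakly equivalent to $\cH_n$; this argument is due to Palais \cite{Palais}. Now apply Corollary~\ref{cor:fan} and divide by $\GL_n(\R)$.
\end{proof}

Membership in $\cC(E)$ can be tested locally.

\begin{lem}\label{lem:local}
Let $f\colon E\to\R$ be homogeneous. Suppose that near every nonzero point, $f$ is of class $C^1$ or agrees with an element of $\cC(E)$. Then $f\in\cC(E)$.
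\end{lem}

\begin{proof}
Suppose first that $f$ is continuous, and is $C^1$ away from the origin on each cone of a complete rational simplicial fan. Cut each cone in a rational simplex. Subdivide these simplices by the $m$-th edgewise subdivision, whose simplices have finitely many shapes and mesh tending to zero, and interpolate $f$ linearly on the resulting cones. The gradients converge uniformly as $m\to\infty$, cf.\ \cite[\S9]{MunkresBook}, so $f\in\cC(E)$.

Next, let $\chi$ be smooth on $E\setminus\{0\}$ and constant along rays. Multiplication by $\chi$ is a bounded operator on homogeneous Lipschitz functions. By the first paragraph it maps a dense subset of $\cC(E)$ into $\cC(E)$, so it preserves $\cC(E)$. The lemma follows by a partition of unity consisting of such functions $\chi$.
\end{proof}

Let $\cD_n\subset\cH_n$ be the subspace of maps that are $C^1$ away from the origin. By Lemma~\ref{lem:local}, it consists of all homogeneous $C^1$ diffeomorphisms of $\R^n\setminus\{0\}$. These are the maps $x\mapsto|x|\,a(x/|x|)\,\varphi(x/|x|)$, where $a$ is a positive $C^1$ function and $\varphi$ is a $C^1$ diffeomorphism of $S^{n-1}$. So $\cD_n$ is weakly equivalent to $\Diff(S^{n-1})$, and $\cD_n/\GL_n(\R)$ to $\Diff(S^{n-1})/\Or(n)$. By the theorems of Smale and Hatcher quoted above,
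\begin{equation}\label{eq:smale}
\GL_c(\R)\subset\cD_c\quad\text{is a weak homotopy equivalence for } 1\le c\le4.
\end{equation}

\subsection{Making a family of fans smooth}
By Theorem~\ref{thm:lip}, what remains of Theorem~\ref{thm:main} is to show that $\cD_n\subset\cH_n$ is a weak equivalence for $n\le5$. We remove the corners of a PL map one dimension at a time, as Munkres does in \cite{Munkres}, but with parameters and continuously in the Lipschitz norm.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Let $T$ be a complete rational simplicial fan in $\R^n$, with a generator fixed on each ray. For a nonzero cone $\sigma$, write $x=x_\sigma+x^\sigma$ with $x_\sigma\in\lin\sigma$ and $x^\sigma\in\sigma^\perp$. Let $m_\sigma(x)$ be the smallest coefficient of $x_\sigma$ with respect to the generators of $\sigma$. The set
\[U_\sigma(\delta)=\{x:|x^\sigma|<\delta\,m_\sigma(x)\}\]
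is an open neighborhood of the relative interior of $\sigma$.

Let $K$ be a Lipschitz constant for the coordinate functions $\xi_v$ of $T$. On $U_\sigma(\delta)$ we have $\xi_v>(1-K\delta)m_\sigma$ for $v\in\sigma$, and $\xi_v<K\delta m_\sigma$ for $v\notin\sigma$. We always take $\delta<1/(2K)$. Then $U_\sigma(\delta)$ meets only cones that contain $\sigma$, and it is disjoint from $U_\tau(\delta)$ unless one of $\sigma,\tau$ contains the other.

Call a homogeneous Lipschitz map $F\colon\R^n\to\R^n$ \Defn{$j$-conical} if it is $C^1$ outside the cones of dimension at most $j$, and if there is a $\delta>0$ such that every nonzero cone $\tau$ of dimension at most $j$ satisfies
\begin{equation}\label{eq:split}
F(x)=A_\tau x_\tau+G_\tau(x^\tau)\qquad\text{on }U_\tau(\delta),
\end{equation}
with $A_\tau$ linear and $G_\tau$ homogeneous. In a family of such maps we require a common $\delta$. Maps that are linear on the cones of $T$ are $(n-1)$-conical, and the $0$-conical elements of $\cH_n$ form $\cD_n$.

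\smallskip
\noindent\textbf{Claim 1:} The components of a $j$-conical map lie in $\cC(\R^n)$.

Put $G_{\{0\}}=F$. We show by descending induction on $\dim\tau\le j$ that the components of $G_\tau$ lie in $\cC(\tau^\perp)$. Let $y_0\in\tau^\perp$ be nonzero, and take $x_0$ far out in the relative interior of $\tau$ (or $x_0=0$ if $\tau=\{0\}$). Then $G_\tau(y)=F(x_0+y)-F(x_0)$ for $y$ near $y_0$, and $x_0+y_0$ lies in the relative interior of a cone $\omega\supsetneq\tau$. If $\dim\omega>j$, then $G_\tau$ is $C^1$ near $y_0$. Otherwise $G_\tau(y)=A_\omega y_\omega+G_\omega(y^\omega)$ near $y_0$, and the components of the right-hand side lie in $\cC(\tau^\perp)$ by induction. Now apply Lemma~\ref{lem:local}.

\smallskip
\noindent\textbf{Claim 2:} Let $n\le5$ and $1\le j\le n-1$. Let $F_s\in\cH_n$, $s\in D^k$, be a continuous family of $j$-conical maps. Let $\Phi_s\in\cD_n$, $s\in\partial D^k$, be a continuous family with $\|F_s-\Phi_s\|\le\eps$, where $0<4\eps<\lambda(\Phi_s)$. Then $(F_s)$ is homotopic in $\cH_n$ to a family of $(j-1)$-conical maps, by a homotopy that stays within $4\eps$ of $\Phi_s$ for $s\in\partial D^k$.

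We modify $F_s$ in the disjoint sets $U_\sigma(\delta)$, where $\dim\sigma=j$. Fix such a cone $\sigma$ and a point $x_0$ in its relative interior.

\emph{The model.} Extend the right-hand side of \eqref{eq:split} for $\sigma$ to a map
\[M_s(x)=A_sx_\sigma+G_s(x^\sigma)\]
on all of $\R^n$. For any $x,y$ and all large $R$ we have
\begin{equation}\label{eq:far}
M_s(x)-M_s(y)=F_s(x+Rx_0)-F_s(y+Rx_0).
\end{equation}
So $M_s$ is Lipschitz, it depends continuously on $s$, and $\lambda(M_s)\ge\lambda(F_s)$. Moreover, $G_s$ is $C^1$ away from the origin, since $U_\sigma(\delta)\setminus\sigma$ misses the cones of dimension at most $j$.

Let $X_s$ be the space of homogeneous maps $G\colon\sigma^\perp\to\R^n$, of class $C^1$ away from the origin, for which $x\mapsto A_sx_\sigma+G(x^\sigma)$ is bi-Lipschitz. We want a homotopy $G_{s,t}\in X_s$, $t\in[0,1]$, from $G_{s,0}=G_s$ to linear maps $G_{s,1}$. We write $M_{s,t}(x)=A_sx_\sigma+G_{s,t}(x^\sigma)$.

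For $s\in\partial D^k$, let $L_s$ be the derivative of $\Phi_s$ at $x_0$. Letting $R\to\infty$ in \eqref{eq:far} gives $\|M_s-L_s\|\le\eps$. We take $G_{s,1}=L_s|_{\sigma^\perp}$ and interpolate linearly. Then $\|M_{s,1}-L_s\|\le\eps$, and hence
\begin{equation}\label{eq:close}
\|M_{s,t}-M_s\|\le2\eps<\lambda(M_s)\qquad(s\in\partial D^k).
\end{equation}
In particular, $G_{s,t}\in X_s$.

To extend this homotopy over $D^k$, choose continuously $B_s\in\GL_n(\R)$ such that $B_sA_s$ is the inclusion of $\lin\sigma$. Composition with $B_s$ identifies $X_s$ with the product of $\cD_{n-j}$ and the vector space of homogeneous $C^1$ maps $\sigma^\perp\to\lin\sigma$. The linear elements of $X_s$ correspond to the product of $\GL_{n-j}(\R)$ and a subspace. Since $n-j\le4$, the extension exists by \eqref{eq:smale}.

Finally, replace each path $t\mapsto G_{s,t}$ by a fine polygonal approximation, run through with speed zero at its corners. This preserves \eqref{eq:close}, and makes $\partial_tG_{s,t}$ continuous in $(s,t)$ with respect to the Lipschitz norm.

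\emph{The cut-off.} We need a smooth substitute for $m_\sigma$. For $y_1,\dots,y_j>0$ put
\[\rho(y)=\int\min\nolimits_i(e^{u_i}y_i)\,\mu(u)\,du,\]
where $\mu$ is a smooth probability density supported in $[-1,0]^j$. In logarithmic coordinates this is a convolution, so $\rho$ is smooth. It is homogeneous, has bounded gradient, satisfies $0<\rho\le\min_iy_i$, and does not depend on those $y_i$ that exceed $e\min_ly_l$. Applying $\rho$ to the coefficients of $x_\sigma$, we define $r(x)=|x^\sigma|/\rho(x_\sigma)$ on $U_\sigma(\delta)$.

Given $\eta>0$, choose a smooth $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ near $0$, vanishes on $[\delta/2,\infty)$, and satisfies $|r\chi'(r)|\le\eta$ for all $r$. This is possible because $\int_0^{\delta/2}dr/r$ diverges. For $a\in[0,1]$ define
\[F^a_s(x)=M_{s,\,a\chi(r(x))}(x)\qquad\text{on }U_\sigma(\delta).\]
Do this for every $j$-dimensional cone $\sigma$, and let $F_s^a=F_s$ elsewhere. The difference $F_s^a-F_s$ is $O(|x^\sigma|)$ on $U_\sigma(\delta)$ and vanishes there outside $U_\sigma(\delta/2)$. So $F^a_s$ is continuous and homogeneous, and it is $C^1$ outside the cones of dimension at most $j$.

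At a point $x\in U_\sigma(\delta)\setminus\sigma$, with $t=a\chi(r(x))$, its derivative is
\[DF_s^a=DM_{s,t}+a\chi'(r)\,\partial_tG_{s,t}(x^\sigma)\otimes\nabla r.\]
We have $|\partial_tG_{s,t}(x^\sigma)|=O(|x^\sigma|)$ and $|\nabla r|\le(1+r|\nabla\rho|)\,r/|x^\sigma|$, and $r<\delta/2$ wherever $\chi'(r)\ne0$. The second term is therefore $O(\eta)$, uniformly in $s$, $a$ and $x$. It follows that $F_s^a$ is Lipschitz, and the same formula shows that it depends continuously on $(s,a)$ in the Lipschitz norm. For small $\eta$ there is a $c>0$, independent of $s$ and $a$, such that
\begin{equation}\label{eq:lower}
|DF_s^a(x)\,v|\ge c\,|v|\qquad\text{for almost all $x$ and all $v$.}
\end{equation}
For $s\in\partial D^k$ and small $\eta$, we get $\|F_s^a-F_s\|\le3\eps$ from \eqref{eq:close}. Thus $\|F_s^a-\Phi_s\|\le4\eps$.

\emph{The maps $F^a_s$ are homeomorphisms.} If $\lambda(F_s^a)>0$, then $F_s^a$ has a Lipschitz inverse. By \eqref{eq:lower}, the derivative of this inverse has norm at most $1/c$ almost everywhere, so $\lambda(F_s^a)\ge c$. The continuous function $a\mapsto\lambda(F_s^a)$ is positive at $a=0$ and takes no value in $(0,c)$. Hence it is positive throughout.

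\emph{The maps $F_s^a$ are $j$-conical.} On a smaller set $U_\sigma(\delta')$ we have $F_s^a=M_{s,a}$, so \eqref{eq:split} holds for $\sigma$. Let $\tau$ be a nonzero cone of dimension less than $j$. If $\tau\not\subset\sigma$, the modification at $\sigma$ does not affect $U_\tau(\delta)$. So let $\tau\subset\sigma$ and $x\in U_\tau(\delta')$. Then
\[x^\sigma=(x^\tau)^\sigma,\qquad x_\sigma=x_\tau+(x^\tau)_\sigma.\]
The coefficients of $x_\sigma$ at the generators outside $\tau$ depend only on $x^\tau$, and are $O(|x^\tau|)$. If $\delta'$ is small, the coefficients at the generators of $\tau$ are positive and more than $e$ times as large in absolute value. Hence the condition $x\in U_\sigma(\delta)$ and the value $r(x)$ depend only on $x^\tau$. So does the modification at $\sigma$, which is
\[G_{s,\,a\chi(r(x))}(x^\sigma)-G_s(x^\sigma)\]
on $U_\sigma(\delta)$ and zero elsewhere. This proves \eqref{eq:split} for $\tau$.

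By Claim 1 we now have $F_s^a\in\cH_n$. Since $F_s^1$ is linear near the relative interior of each $j$-dimensional cone, it is $(j-1)$-conical. This proves Claim 2.

\smallskip
\noindent\textbf{Claim 3:} For $n\le5$, the inclusion $\cD_n\subset\cH_n$ is a weak homotopy equivalence.

Let $\Phi\colon(D^k,\partial D^k)\to(\cH_n,\cD_n)$ be continuous, where $k\ge0$. Choose $\eps>0$ with $4^{n-1}\eps<\lambda(\Phi_s)$ for all $s$. As in the proof of Theorem~\ref{thm:lip}, deform $\Phi$ linearly to an $\eps$-close family of maps that are linear on the cones of one rational simplicial fan $T$. Now apply Claim 2 for $j=n-1,\dots,1$, multiplying $\eps$ by $4$ after each step. We arrive at a family $\Psi_s\in\cD_n$.

For $s\in\partial D^k$, the entire homotopy takes place in the open ball of radius $\lambda(\Phi_s)$ about $\Phi_s$. This ball is convex and contained in $\cH_n$. So over the boundary we can deform our homotopy, keeping its ends fixed, to the segment from $\Phi_s$ to $\Psi_s$, which lies in $\cD_n$. Therefore $\Phi$ is homotopic, as a map of pairs, to a map into $\cD_n$.

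\smallskip
Dividing by $\GL_n(\R)$ and using Theorem~\ref{thm:lip} completes the proof.
\end{proof}

\subsection{Higher dimensions}
For $d\ge5$ the argument above breaks down at cones of codimension five, because \eqref{eq:smale} is false for $c=5$. We do not identify $\cR_\infty(\Delta)$ with a classical space in this range. The exotic families found in dimension four do, however, persist.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:high}}]
The first assertion is contained in Theorem~\ref{thm:lip}. For the second, by Theorems~\ref{thm:main} and~\ref{thm:lip}, it suffices to show that $\cH_n/\GL_n(\R)$ is a retract of $\cH_{n+1}/\GL_{n+1}(\R)$. It maps to that space by $F\mapsto F\times\mathrm{id}_\R$.

Conversely, let $F\in\cH_{n+1}$, let $e$ be the last basis vector, and put
\[F'(y)=\lim_{R\to\infty}\bigl(F(y+Re)-F(Re)\bigr),\qquad y\in\R^n.\]
For maps that are linear on a rational fan, this limit exists and is again such a map. The operation does not increase Lipschitz norms. So it is defined and continuous on $\cC(\R^{n+1})^{n+1}$, with values in $\cC(\R^n)^{n+1}$.

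The map $y+te\mapsto F'(y)+tF(e)$ is a pointwise limit of translates of $F$, and is therefore a bi-Lipschitz homeomorphism of $\R^{n+1}$. It follows that $F'$ induces a bi-Lipschitz homeomorphism
\[\R^n\longrightarrow\R^{n+1}/\R F(e).\]
After a choice of basis in the target, this is an element of $\cH_n$. Its class modulo $\GL_n(\R)$ depends continuously on $F$, and only on the class of $F$ modulo $\GL_{n+1}(\R)$. Applied to $F\times\mathrm{id}_\R$, the construction returns the class of $F$.
\end{proof}

\end{document}
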